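\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\agr}{\mathrm{agr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\title{Optimal List Size for Reed-Solomon Codes without Folding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A folded Reed-Solomon code is obtained by bundling the symbols of the Reed-Solomon code with evaluation points $1,\gamma,\dots,\gamma^{n-1}$. We show that optimal list size does not require the bundling. If the order of $\gamma$ exceeds $n$ by a large enough constant factor, then the unfolded code of rate $R$ has lists of size $\calO(1/\eps)$ at radius $1-R-\eps$. This holds over every field. In particular, it applies to shortened primitive Reed-Solomon codes over binary extension fields of linear size.

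More generally, for every $L\ge1$ these codes have lists of size $L$ at radius arbitrarily close to the optimal value $\frac{L}{L+1}(1-R)$. The same is true for the evaluation points $1,2,\dots,n$ in large enough characteristic, and for folded codes with any folding parameter. We also obtain list recovery and proximity gaps up to capacity.

The proof establishes the subspace design inequality of Guruswami and Kopparty for unfolded codes, under the condition that few distinct subspaces occur. To do so, we apply the folded Wronskian to a large space of polynomials in the logarithmic derivatives of a reduced interpolation basis.
\end{abstract}

\section{Introduction}

A code of blocklength $n$ over an alphabet $\Sigma$ is a set $\mathcal C\subseteq\Sigma^n$, and its rate is $R=\frac1n\log_{|\Sigma|}|\mathcal C|$. By the Singleton bound, a decoder that must name a single codeword can tolerate an error fraction of at most about $\frac{1-R}{2}$. A list decoder may instead name all codewords close to the received word. Over large alphabets, this allows any error fraction $1-R-\eps$ with short lists, and $1-R$ is called the list decoding capacity.

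The finer tradeoff is also known. With lists of size $L$, the radius is asymptotically at most $\frac{L}{L+1}(1-R)$. This is the generalized Singleton bound of Shangguan and Tamo \cite{ST20}. It forces lists of size $\Omega(1/\eps)$ at gap $\eps$ from capacity, for any fixed rate. Random codes approach this bound, and a central question is which algebraic codes do.

\subsection{Folded Reed-Solomon Codes}

Fix a field $\F$ and an element $\gamma\in\F$ of multiplicative order at least $n$. The classical Reed-Solomon (RS) code encodes a polynomial $f$ of degree less than $Rn$ as
\begin{equation}\label{eq:rs}
 f\longmapsto\big(f(1),f(\gamma),\dots,f(\gamma^{n-1})\big).
\end{equation}
Its $m$-folded version treats each block of $m$ consecutive values as one symbol. Guruswami and Rudra \cite{GR08} proved that folded RS codes reach capacity with lists of polynomial size, and a linear-algebraic proof followed in \cite{Gur11}. The list size was reduced to $(1/\eps)^{\calO(1/\eps)}$ in \cite{KRSW23,Tam24}, and to $\calO(1/\eps^2)$ by Srivastava \cite{Sri24}. Chen and Zhang \cite{CZ25} obtained lists of size $L$ at radius
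\[
 \frac{L}{L+1}\left(1-\frac{m}{m-L+1}R\right).
\]
The last two results rest on the folded Wronskian of Guruswami and Kopparty \cite{GK16}. An agreement on a folded symbol is an agreement on $m$ consecutive powers of $\gamma$, and such a run produces zeros of the Wronskian. Reaching gap $\eps$ in this way takes $m\approx1/\eps^2$. For $m=1$ there need not be any runs, and the argument gives only unique decoding.

\subsection{Unfolded Codes}

RS codes with \emph{random} evaluation points approach the generalized Singleton bound \cite{BGM23}, even over fields of linear size \cite{GZ23,AGL24}. There are now also deterministic constructions of evaluation sets, including ones that reach capacity over extension fields \cite{AGG26b} and over prime fields of linear size \cite{Exp26}; see also \cite{CGG26}. For \emph{arbitrary} evaluation points in prime fields, Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} reached capacity with lists of size polynomial in the field size. The bound $n^{\calO_\eps(1)}$ appears in \cite{Jer26,HKS26}.

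For the code \eqref{eq:rs} at full length, there are strong negative results. In fixed characteristic, it can have superpolynomial lists just beyond the Johnson radius $1-\sqrt R$ \cite{AGG26a,Zhu26}. Over prime fields, it can have polynomially large lists at a constant gap from capacity \cite{AGG26a}. One might conclude that small lists require either folding or a less structured evaluation set.

\section{Our Results}

We show that it is enough to shorten the code by a constant factor. Write $\RS(S,k)$ for the code that evaluates polynomials of degree less than $k$ on a set $S$ of $n$ points, and let $R=k/n$. We write $\agr(f,g)$ for fractional agreement, and $\calL(g,\eta)$ for the set of codewords at fractional distance less than $\eta$ from $g$.

\begin{theorem}\label{thm:main}
For every $L\ge1$ and $\eps\in(0,1)$ there is $C=2^{\calO(L^6/\eps^4)}$ with the following property. Let $\F$ be any field, let $n\ge2^C$, and suppose that either
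\begin{enumerate}
\item[(i)] $S=\{1,\gamma,\dots,\gamma^{n-1}\}$, where $\gamma\in\F^*$ has order at least $Cn$, or
\item[(ii)] $S=\{1,2,\dots,n\}$, and $\F$ has characteristic zero or at least $Cn$.
\end{enumerate}
Then for every $k\le n$, every $g\in\F^S$ and all distinct $f_0,\dots,f_L\in\RS(S,k)$,
\begin{equation}\label{eq:avg}
 \sum_{i=0}^L\agr(f_i,g)\le1+L(R+\eps).
\end{equation}
In particular, $\left|\calL\left(g,\frac{L}{L+1}(1-R-\eps)\right)\right|\le L$.
\end{theorem}

Using $\eps/2$ in place of $\eps$ gives lists of size $\lceil2/\eps\rceil$ at radius $1-R-\eps$. Case (i) covers the first $n$ powers of any primitive element of any finite field with more than $Cn$ elements. To our knowledge, no constant bound on the list size near capacity was known for these codes, and in fixed characteristic no polynomial bound was known. Over prime fields of size $\calO(n)$, the lists can be found in deterministic polynomial time by the algorithm of \cite{Jer26}.

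Folding never decreases the fractional distance between two words. So the dependence on the folding parameter in \cite{Sri24,CZ25} disappears.

\begin{corollary}
In case (i) of Theorem~\ref{thm:main}, the $m$-folded RS code has lists of size at most $L$ at radius $\frac{L}{L+1}(1-R-\eps)$, for every $m\ge1$ dividing $n$.
\end{corollary}

\subsection{Subspace Designs without Folding}

Let $\calH$ be a low-dimensional space of messages, and let $\calH_\alpha$ consist of those that vanish at coordinate $\alpha$. For folded RS codes, \cite{GK16} shows that the average of $\dim\calH_\alpha$ is at most about $R\dim\calH$. For unfolded codes this is false, since $\calH_\alpha$ has codimension at most one.

However, list decoding does not use the entire kernel at $\alpha$. It uses the span of the differences between list elements that agree with $g$ there. A list of bounded size gives only boundedly many such subspaces. This suggests the following definition.

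\begin{definition}[Design]\label{def:design}
A set $S\subseteq\F$ of size $n$ is an \emph{$(r,s,\eps)$-design} if the following holds for all $k\ge1$. Let $\calH\subseteq\F[X]^{<k}$ be a subspace of dimension at most $r$. For $\alpha\in S$, let $\calH_\alpha\subseteq\calH$ be a subspace whose elements vanish at $\alpha$. If the $\calH_\alpha$ take at most $s$ distinct values, then
\[
 \sum_{\alpha\in S}\dim\calH_\alpha\le(k+\eps n)\dim\calH .
\]
\end{definition}

Our main technical result is that progressions are designs, as are unions of long progressions with a common step. A \emph{shift} is a map $\sigma(X)=\gamma X$ or $\sigma(X)=X+\gamma$ with $\gamma\in\F^*$. Its order under composition, possibly infinite, is denoted $\ord\sigma$.

\begin{definition}[Regular set]
A set $S\subseteq\F$ of size $n\ge1$ is \emph{$C$-regular} if there is a shift $\sigma$ with no fixed point in $S$ such that $\ord\sigma\ge Cn$ and $|S\setminus\sigma(S)|\le2^{-C}n$.
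\end{definition}

For $C\ge2$, a regular set cannot contain an orbit of $\sigma$. Thus $|S\setminus\sigma(S)|\ge1$ counts its maximal runs, and $n\ge2^C$. The sets in Theorem~\ref{thm:main} consist of a single run and are $C$-regular.

\begin{theorem}\label{thm:design}
Let $r,s\ge1$ and $\eps\in(0,1)$, and put $\Lambda=\lceil6000r^3/\eps^2+\ln(rs+s)\rceil$ and $C=4^{\Lambda^2}$. Every $C$-regular subset of every field is an $(r,s,\eps)$-design.
\end{theorem}

Section~\ref{sec:lists} deduces Theorem~\ref{thm:main}. It also gives list recovery with constant list size and proximity gaps with $\calO(n)$ exceptions, both up to capacity. Finally, it extends these results to all sets $S\subseteq\F_p$ with $|S+S|=\calO(|S|)$ whose size lies between a large constant and a small constant times $p$.

\subsection{Wronskians of Derivatives}

We sketch the idea on a simpler question. Can a nonconstant polynomial $f$ of degree $k$ take values in $\{0,1\}$ on a subset $S_0$ of a progression with $|S_0|\ge k+\eps n$? The set $S_0$ may contain no long runs. Take a large independent collection of monomials in $f$ and its derivatives, and form its folded Wronskian. The rows correspond to consecutive points of the progression. The Taylor coefficients in a row are values of further polynomials in the derivatives of $f$. On $S_0$, every multiple of $f(f-1)$ vanishes, so these values span a small space. Hence the rows coming from $S_0$ are dependent to high order, wherever they are placed. This gives the Wronskian more zeros than its degree allows.

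For Theorem~\ref{thm:design}, several linear conditions hold at each point, and the sketch uses only one of them. We therefore set aside a small part of $S$, and let $G$ be a reduced basis for the polynomial vectors that meet the conditions at all other points. We work with the logarithmic derivatives of $G$. They have degree at most zero, and we show that their poles almost entirely cancel in the Wronskian. There is then almost no degree to pay for, and a single condition at each point that was set aside is enough. The conclusion is that most of these points behave like generic points with respect to $G$. Letting the small part range over a partition of $S$ completes the proof.

The use of many derivatives that are absent from the received word, weighted by their order, comes from the interpolation method of \cite{BCPZZ26}. Obtaining zeros of a determinant from row operations on Taylor expansions is the determinant method of Bombieri and Pila \cite{BP89}. Our contributions are the combination of these ideas with the folded Wronskian, the cancellation of poles in Lemma~\ref{lem:poles}, and the reduction in Section~\ref{sec:design}. We never solve a differential equation, which is why small characteristic causes no difficulty.

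\subsection{Discussion}

The condition on the order cannot be removed, by the full-length examples in \cite{AGG26a,Zhu26}. In fact, $C$ must grow with the parameters, as the subspace polynomials of \cite{BKR10} show. Fix a prime power $Q\ge3$, let $q$ be a large power of $Q$, and take $n=2q/Q$ nonzero points of $\F_q$. Each $\F_Q$-hyperplane through the origin has vanishing polynomial $X^{q/Q}-f$ with $\deg f\le q/Q^2$. These $f$ lie in a code of rate about $\frac1{2Q}$, and their average agreement with $X^{q/Q}$ is about $\frac1Q$. So \eqref{eq:avg} fails for $L=1/\eps=8Q$, although $q/n=Q/2$.

Our constants are far larger than this example requires, and the result is only asymptotic. Can $C$ and the smallest admissible $n$ be polynomial in $L/\eps$? We also give no decoding algorithm in small characteristic. Lastly, the proof does not apply to multiplicative subgroups, or to arbitrary evaluation sets in large prime fields.

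\section{Preliminaries}

\begin{definition}[Agreement and lists]
For $f,g\in\F^S$, let $\agr(f,g)$ be the fraction of $\alpha\in S$ with $f(\alpha)=g(\alpha)$. We identify codewords with polynomials and set
\[
 \calL(g,\eta)=\{f\in\RS(S,k):1-\agr(f,g)<\eta\}.
\]
\end{definition}

The degree of a rational function is the degree of its numerator minus that of its denominator. Over an algebraically closed field, a nonzero $w\in\F(X)$ satisfies $\deg w=\sum_{\alpha\in\F}\ord_\alpha w$, where poles have negative order. The degree of a vector is the largest degree of an entry.

We need the folded Wronskian criterion \cite{GK16} and its additive analogue.

\begin{lemma}\label{lem:wronskian}
Let $\sigma$ be a shift, and let $w_1,\dots,w_\rho\in\F[X]$ be linearly independent and of degree less than $\ord\sigma$. Then $\det\big(w_a(\sigma^jX)\big)_{0\le j<\rho,\;1\le a\le\rho}\neq0$.
\end{lemma}

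\begin{proof}
After column operations, the $w_a$ are monic with distinct degrees $e_a$. If $\sigma X=\gamma X$, the coefficient of $X^{\sum e_a}$ is the Vandermonde determinant of the distinct elements $\gamma^{e_a}$.

If $\sigma X=X+\gamma$, row operations replace row $j$ by the $j$-th finite differences. The entry in column $a$ then has degree at most $e_a-j$, with coefficient $\gamma^je_a(e_a-1)\cdots(e_a-j+1)$ in that degree. The determinant of these coefficients is a power of $\gamma$ times $\prod_{a<b}(e_b-e_a)$. It is nonzero because $0\le e_a<\ord\sigma$.
\end{proof}

We also use the Popov normal form of a polynomial matrix (see \cite{Kai80}).

\begin{lemma}\label{lem:popov}
Let $\calE\subseteq\F[X]^r$ be an $\F[X]$-submodule that contains $\Delta\cdot\F[X]^r$ for some nonzero polynomial $\Delta$ of degree at most $n$. There is a nonsingular $r\times r$ matrix $G$ with columns in $\calE$ such that
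\begin{enumerate}
\item[(i)] every $f\in\calE$ is an $\F[X]$-combination of the columns of degree at most $\deg f$, and
\item[(ii)] for some integers $0\le d_a\le n$, row $a$ of $G$ has degree at most $d_a$, and column $a$ of $G^{-1}$ has degree at most $-d_a$.
\end{enumerate}
We call $G$ a \emph{reduced basis} of $\calE$.
\end{lemma}

\begin{proof}
Order the terms $X^ie_a$ first by $i$ and then by $a$, where the $e_a$ are the unit vectors. Let $d_a\le n$ be least such that $X^{d_a}e_a$ is the leading term of some $g_a\in\calE$. By division, we may assume that every other term $X^ie_b$ of $g_a$ has $i<d_b$. Let the $g_a$ be the columns of $G$. Division gives (i). In row $a$, the diagonal entry has degree $d_a$ and the others have smaller degree. Hence $\deg\det G=\sum_ad_a$, and Cramer's rule gives (ii).
\end{proof}

\section{From designs to Hamming balls}\label{sec:lists}

This section derives the coding results from Theorem~\ref{thm:design}. The arguments are known for folded codes, and the point to check is that they involve few distinct subspaces. We begin with the partition argument of Chen and Zhang \cite{CZ25}. Together with Theorem~\ref{thm:design}, it proves Theorem~\ref{thm:main}.

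\begin{lemma}\label{lem:singleton}
If $S$ is an $(L,2^{L+1},\eps)$-design, then \eqref{eq:avg} holds for all $g\in\F^S$ and all distinct $f_0,\dots,f_L\in\RS(S,k)$.
\end{lemma}

\begin{proof}
Let $I_\alpha=\{i:f_i(\alpha)=g(\alpha)\}$, and write $x_+=\max(x,0)$. For nonempty $J\subseteq\{0,\dots,L\}$, put $\phi(J)=\sum_{\alpha\in S}(|I_\alpha\cap J|-1)_+$. We show by induction on $|J|$ that
\[
 \phi(J)\le(|J|-1)(k+\eps n).
\]
The case $J=\{0,\dots,L\}$ gives \eqref{eq:avg}, and the case $|J|=1$ is trivial.

Suppose the affine span of $\{f_i:i\in J\}$ has dimension $t\ge1$, and let $\calH$ be the corresponding linear space. Choose affine subspaces $A_0\subset\dots\subset A_t$, with $\dim A_j=j$, each spanned by some of these $f_i$. Let $J_j$ consist of the $i\in J$ for which $A_j$ is the first one containing $f_i$. This partitions $J$ into $t+1$ nonempty parts, and polynomials taken from distinct parts are affinely independent.

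Let $\calH_\alpha$ be the span of the differences $f_i-f_{i'}$ with $i,i'\in I_\alpha\cap J$. Its elements vanish at $\alpha$, and it depends only on $I_\alpha\cap J$. If $I_\alpha$ meets $c_\alpha$ parts, then $\dim\calH_\alpha\ge(c_\alpha-1)_+$. By the design property and induction,
\[
 \phi(J)=\sum_\alpha(c_\alpha-1)_++\sum_{j=0}^t\phi(J_j)
 \le\Big(t+\sum_{j=0}^t(|J_j|-1)\Big)(k+\eps n)=(|J|-1)(k+\eps n).\qedhere
\]
\end{proof}

Next we treat list recovery, and the strong form of proximity gaps known as mutual correlated agreement. The counting is the pinning argument of \cite{KRSW23,Tam24}. Proximity gaps were first connected to subspace designs in \cite{GG25}; see also \cite{JLR26}.

\begin{lemma}\label{lem:recovery}
Let $\ell\ge2$, $\eps\in(0,1)$ and $r=\lfloor2\ell/\eps\rfloor+1$. Suppose that $S$ is an $(r,(\ell+1)^r,\eps/2)$-design.
\begin{enumerate}
\item[(i)] Given sets $Y_\alpha\subseteq\F$ of size at most $\ell$, at most $(\ell/\eps)^{2\ell/\eps}$ codewords $f\in\RS(S,k)$ satisfy $f(\alpha)\in Y_\alpha$ at $k+\eps n$ or more points.
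\item[(ii)] Given $g_0,g_1\in\F^S$, call $z\in\F$ \emph{bad} if there is a set of at least $k+\eps n$ points on which $g_0+zg_1$ equals a codeword, but $g_0$ or $g_1$ does not. There are at most $n\,\eps^{-2\ell/\eps}$ bad $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (ii), fix such a set and codeword $f_z$ for every bad $z$. In both parts, we first show that the codewords in question span a space of dimension $d<r$. Otherwise pick $r$ independent ones, and let $I_\alpha\subseteq[r]$ index those whose agreement set contains $\alpha$. In (i), let $\calH_\alpha$ be spanned by the $f_i-f_j$ with $f_i(\alpha)=f_j(\alpha)\in Y_\alpha$. In (ii), let
\[
 \calH_\alpha=\Big\{\sum_{i\in I_\alpha}c_if_{z_i}\;:\;\sum_{i\in I_\alpha}c_i=\sum_{i\in I_\alpha}c_iz_i=0\Big\}.
\]
In either case $\calH_\alpha$ vanishes at $\alpha$, takes at most $(\ell+1)^r$ values, and has dimension at least $|I_\alpha|-\ell$. Thus $r(k+\eps n)-\ell n\le r(k+\eps n/2)$, contradicting the choice of $r$.

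Let $\calH$ be the span, of dimension $d\le2\ell/\eps$. Call a tuple in $S^d$ \emph{determining} if evaluation on it is a bijection $\calH\to\F^d$. Every set of at least $k+\eps n$ points contains at least $(\eps n)^d$ determining tuples. Indeed, choose the points in turn, each time avoiding the fewer than $k$ roots of a nonzero element of $\calH$ that vanishes at the earlier points.

In (i), a determining tuple lies in the agreement sets of at most $\ell^d$ codewords. In (ii), let $p_0,p_1\in\calH$ interpolate $g_0,g_1$ on the tuple. If the set chosen for $z$ contains the tuple, then $f_z=p_0+zp_1$. That set also contains a point $\alpha$ where $(p_0,p_1)$ differs from $(g_0,g_1)$, and the equation $(g_0-p_0)(\alpha)+z(g_1-p_1)(\alpha)=0$ determines $z$. So the tuple serves at most $n$ bad $z$. Double counting over the $n^d$ tuples proves both parts.
\end{proof}

Both lemmas also apply to evaluation sets with small sumset.

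\begin{corollary}
For all $K,r,s,\eps$ there is $C'$ such that, for $p$ prime, every $S\subseteq\F_p$ with $|S+S|\le K|S|$ and $C'\le|S|\le p/C'$ is an $(r,s,\eps)$-design.
\end{corollary}

\begin{proof}
By the theorem of Green and Ruzsa \cite{GrR07}, $S$ lies in a set $H+P$ of size at most $K'|S|$, where $H$ is a subgroup and $P$ is a generalized arithmetic progression of dimension at most $K'$. Here $K'$ depends only on $K$. For $C'>K'$, the subgroup is trivial. Some side of $P$ has nonzero step and length at least $|S|^{1/K'}$, so every maximal run of $P$ with this step is at least that long. For large $C'$, Theorem~\ref{thm:design} shows that $P$ is an $(r,s+1,\eps/K')$-design. Apply this with $\calH_\alpha=0$ for $\alpha\in P\setminus S$.
\end{proof}

\section{Getting more out of the folded Wronskian}\label{sec:key}

From now on $\F$ is algebraically closed. Given subspaces $V_\alpha\subseteq\F^r$ for $\alpha$ in a finite set $S_1$, define
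\[
 \calE(S_1)=\{f\in\F[X]^r:f(\alpha)\in V_\alpha\text{ for all }\alpha\in S_1\}.
\]
This module contains $\Delta_{S_1}\F[X]^r$, where $\Delta_{S_1}=\prod_{\alpha\in S_1}(X-\alpha)$. We show that its reduced basis satisfies no unexpected equation at many other points of a regular set.

\begin{theorem}\label{thm:generic}
Let $r,s,d\ge1$ and $\delta\in(0,1)$. Let $\Lambda\ge600r^2/\delta+\ln(d+s)$ be an integer, and let $S$ be $C$-regular of size $n$, where $C=4^{\Lambda^2}$. Let $S_1\subseteq S$, suppose the subspaces $V_\alpha$ for $\alpha\in S_1$ take at most $s$ values, and let $G$ be a reduced basis of $\calE(S_1)$.

Suppose $u\in\F[X]$ is nonzero and can be written as a polynomial over $\F$ of degree at most $d$ in the entries of $G$. Then $u$ has at most $\delta n$ roots in $S\setminus S_1$.
\end{theorem}

The rest of this section is the proof. Let $S_0$ be the set of roots of $u$ in $S\setminus S_1$, and let $\sigma$ be the shift for which $S$ is regular. We fix the integers
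\[
 A=2^{\Lambda^2},\qquad B_0=12r^2\Lambda A,\qquad B=30r^2\Lambda^2A,\qquad m_0=\tfrac12\Lambda^2A,\qquad m_1=133r^2\Lambda A .
\]
In the Wronskian, a row from $S_0$ will contribute a zero of order about $m_0$. A row from $S_1$ will cost a pole of order only about $m_1$, which is much smaller.

\subsection{Monomials in the logarithmic derivatives}

We use Taylor expansions that commute with $\sigma$. If $\sigma$ is multiplicative, put $x\oplus t=x(1+t)$ and $c=1$. If it is additive, put $x\oplus t=x+t$ and $c=0$. In both cases,
\[
 \sigma(x\oplus t)=\sigma(x)\oplus t,\qquad(x\oplus T)\oplus t=x\oplus(T+t+cTt).
\]
For $w\in\F(X)$, define $w^{[j]}\in\F(X)$ by $w(X\oplus t)=\sum_{j\ge0}w^{[j]}t^j$. If $w$ is a polynomial, then so is $w^{[j]}$, and $\deg w^{[j]}\le\deg w$. When $\beta$ is not fixed by $\sigma$, the Laurent series $w(\beta\oplus T)$ has order $\ord_\beta w$ in $T$. We denote its coefficients by $[T^m]\,w(\beta\oplus T)$.

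Define $M_j=G^{-1}G^{[j]}$ for $j\ge1$. Our \emph{generators} are the entries of $G$ and $G^{-1}$, which we call \emph{basic} and give weight $1$, and the entries of the $M_j$, which get weight $\Lambda j$. A \emph{monomial} is a formal product of generators. Its weight is the sum of their weights, and its value lies in $\F(X)$. For $W\in\mathbb Z$, let
\[
 U(W)=\operatorname{span}_\F\{\text{values of monomials of weight at most }W\},\qquad h(W)=\dim U(W).
\]
Thus $h(W)=0$ for $W<0$, and $u\in U(d)$.

\begin{claim}\label{claim:basic}
\begin{enumerate}
\item[(i)] The poles of each generator in $\F$ are simple and lie in $S_1$. Basic generators have degree at most $n$, and the others have degree at most $0$.
\item[(ii)] If $w\in U(W)$, then $w^{[m]}\in U(W+\Lambda m)$.
\end{enumerate}
\end{claim}

\begin{proof}
The matrix $\Delta_{S_1}G^{-1}$ is polynomial because $\calE(S_1)\supseteq\Delta_{S_1}\F[X]^r$. The degree bounds follow from Lemma~\ref{lem:popov}(ii). This proves (i).

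For (ii), let $M(t)=I+\sum_{j\ge1}M_jt^j=G^{-1}G(X\oplus t)$. The substitution $X\mapsto X\oplus T$ sends
\[
 G\mapsto GM(T),\qquad G^{-1}\mapsto M(T)^{-1}G^{-1},\qquad M(t)\mapsto M(T)^{-1}M(T+t+cTt).
\]
In the first two, the coefficient of $T^m$ has entries in $U(1+\Lambda m)$. In the third, the coefficient of $T^mt^j$ has entries in $U(\Lambda(m+j))$. So (ii) holds for generators, and hence for their products.
\end{proof}

\subsection{Ranks of Taylor coefficients}

We now bound the rank of the low-order coefficients, first on $S_0$ and then on $S_1$.

\begin{lemma}\label{lem:zeros}
The functions $\beta\mapsto[T^m]\,w(\beta\oplus T)$ on $S_0$, for $w\in U(W)$ and $m<m_0$, span a space of dimension at most
\[
 \rho_0(W):=h(W+\Lambda m_0)-h(W+\Lambda m_0-d).
\]
\end{lemma}

\begin{proof}
By Claim~\ref{claim:basic}, these functions are restrictions to $S_0$ of elements of $U(W+\Lambda m_0)$. The kernel of restriction contains $u\cdot U(W+\Lambda m_0-d)$. Since $u\neq0$, this subspace has dimension $h(W+\Lambda m_0-d)$.
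\end{proof}

Call a monomial \emph{short} if it has at most $B$ factors, at most $B_0$ of them are basic, and it involves no $M_j$ with $j>12r^2A^2$. A short monomial can have a pole of order up to $B$. The next lemma bounds the rank of the part beyond order $m_1$.

\begin{lemma}\label{lem:poles}
Fix $V\subseteq\F^r$, and let $S_V=\{\beta\in S_1:V_\beta=V\}$. The functions $\beta\mapsto[T^m]\,w(\beta\oplus T)$ on $S_V$, for short monomials $w$ of weight at most $W$ and $m\le-m_1$, span a space of dimension at most
\[
 \rho_1(W):=h(W-\Lambda^2A).
\]
\end{lemma}

\begin{proof}
Let $E$ be a projection matrix with kernel $V$, and put $\Gamma(x)=I-E+xE$, so that $\Gamma(x)\Gamma(y)=\Gamma(xy)$. For $\beta\in S_V$, let $\tau_\beta=X/\beta-1$ in the multiplicative case and $\tau_\beta=X-\beta$ in the additive case. Then
\[
 \tau_\beta(\beta\oplus T)=T,\qquad\tau_\beta(X\oplus t)=\tau_\beta+t+c\tau_\beta t.
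\]
We remove the singularity of $G$ at $\beta$ by setting $G_\beta=\Gamma(\tau_\beta)^{-1}G$. This matrix is polynomial, because $EG(\beta)=0$. Its inverse $G^{-1}\Gamma(\tau_\beta)$ has no pole at $\beta$, because the columns of $\Delta_{S_1\setminus\{\beta\}}\Gamma(\tau_\beta)$ lie in $\calE(S_1)$.

Let $\bar Y,Y_0,Y_1,\dots$ be $r\times r$ matrices of indeterminates. Give the entries of $Y_j$ \emph{level} $j$, and those of $\bar Y$ level $0$. Let $\calJ(J,e)$ be the span of all products of at most $e$ entries with total level at most $J$. For a nonsingular matrix $H$ over $\F(X)$ and $p\in\calJ(J,e)$, let $p[H]\in\F(X)$ be the result of substituting $\bar Y=H^{-1}$ and $Y_j=H^{[j]}$. We use three facts.

\medskip\noindent\emph{(a) If $p\in\calJ(J,e)$ and $\Lambda J$ is an integer, then $p[G]\in U(\Lambda J+e)$.}
This holds because $G^{[j]}=GM_j$.

\medskip\noindent\emph{(b) If $p\in\calJ(J,e)$ and $i\ge0$, there is $p'\in\calJ(J+i,e+2i)$ with $(p[H])^{[i]}=p'[H]$ for all $H$.}
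The coefficient of $T^i$ in $H^{[j]}(X\oplus T)$ is a fixed linear combination of the $H^{[l]}$ with $l\le i+j$. By the geometric series, the coefficient of $T^i$ in $H(X\oplus T)^{-1}$ is a fixed sum of products of level $i$ with at most $2i+1$ factors. Multiplying these expansions gives (b).

\medskip\noindent\emph{(c) If $\Lambda J$ is an integer, the functions $\beta\mapsto p[G_\beta](\beta)$ on $S_V$, for $p\in\calJ(J,e)$, span a space of dimension at most $h(\Lambda J+e)$.}
Let $\tau$ be a new indeterminate, and expand
\[
 \Gamma(\tau+t+c\tau t)^{-1}G(X\oplus t)=\sum_{j\ge0}N_jt^j .
\]
The entries of $N_j$ are $\F[\tau,\tau^{-1}]$-linear combinations of entries of $G^{[l]}$ with $l\le j$, and $N_0^{-1}=G^{-1}\Gamma(\tau)$. Let $\Phi(p)$ be the result of substituting $\bar Y=N_0^{-1}$ and $Y_j=N_j$ in $p$. By (a), $\Phi(p)$ lies in the $\F[\tau,\tau^{-1}]$-span of $U(\Lambda J+e)$. Setting $\tau=\tau_\beta$ in $\Phi(p)$ gives $p[G_\beta]$.

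Now take any $h(\Lambda J+e)+1$ elements $p_i\in\calJ(J,e)$. There is a nontrivial relation $\sum_ia_i(\tau)\Phi(p_i)=0$ with $a_i\in\F[\tau]$. After dividing by a power of $\tau$, some $a_i(0)$ is nonzero. Set $\tau=\tau_\beta$ and then evaluate at $X=\beta$, where no $p_i[G_\beta]$ has a pole. We obtain $\sum_ia_i(0)\,p_i[G_\beta](\beta)=0$ for all $\beta\in S_V$. This proves (c).

\medskip
It remains to express the generators through $G_\beta$. We have $G=\Gamma(\tau_\beta)G_\beta$ and $G^{-1}=G_\beta^{-1}\Gamma(\tau_\beta^{-1})$. Also $M(t)=G_\beta^{-1}\big(I+(c+\tau_\beta^{-1})tE\big)G_\beta(X\oplus t)$, so
\[
 M_j=G_\beta^{-1}G_\beta^{[j]}+(c+\tau_\beta^{-1})\,G_\beta^{-1}EG_\beta^{[j-1]} .
\]
Thus every factor $\tau_\beta^{-1}$ that comes from some $M_j$ lowers the level by one. In a short monomial, at most $B_0$ such factors come from basic generators. A short monomial $w$ of weight at most $W$ can therefore be written as
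\[
 w=\sum_{i=-B_0}^{B}\tau_\beta^{-i}\,p_i[G_\beta],\qquad p_i\in\calJ(W/\Lambda+B_0-i,\;2B),
\]
where the $p_i$ do not depend on $\beta\in S_V$. It follows that
\[
 [T^m]\,w(\beta\oplus T)=\sum_{i:\;m+i\ge0}\big(p_i[G_\beta]\big)^{[m+i]}(\beta).
\]
For $m\le-m_1$ we have $m+i\le B$. By (b), the right side is $p[G_\beta](\beta)$ for some $p\in\calJ(W/\Lambda+B_0-m_1,4B)$ independent of $\beta$. By (c), the dimension in question is at most
\[
 h\big(W+\Lambda(B_0-m_1)+4B\big)=h(W-r^2\Lambda^2A)\le\rho_1(W).\qedhere
\]
\end{proof}

\subsection{Choosing the monomials}

We know nothing about the relations among the generators, so we cannot compute $h$. An averaging argument nevertheless finds a weight at which both ranks are small.

\begin{lemma}\label{lem:choice}
Let $\eta=2(d+s)e^{-\Lambda}$. There are an integer $W$ and short monomials $w_1,\dots,w_\rho$ of weight at most $W$, with values linearly independent over $\F$, such that
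\[
 1\le\rho\le2^C\qquad\text{and}\qquad\rho_0(W)+s\rho_1(W)\le\eta\rho .
\]
\end{lemma}

\begin{proof}
Order the monomials by weight, breaking ties lexicographically. Call a monomial \emph{standard} if its value is not in the span of the values of smaller ones. The standard monomials of weight at most $W$ give a basis of $U(W)$. Since the order respects multiplication, every divisor of a standard monomial is standard.

Put $z=e^{-1/(\Lambda A)}$, and let $Z$ be the sum of $z^{\mathrm{weight}}$ over all standard monomials. It is finite, being at most $(1-z)^{-2r^2}\prod_{j\ge1}(1-z^{\Lambda j})^{-r^2}$. Draw a standard monomial with probability $z^{\mathrm{weight}}/Z$. Division by the $a$-th power of a generator of weight $\omega$ is injective and preserves standardness. So this power divides the monomial with probability at most $z^{a\omega}$, and the expected exponent of the generator is at most $1/(z^{-\omega}-1)$. Consequently,
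\begin{align*}
 \mathbb E[\text{number of basic factors}]&\le2r^2\Lambda A,\\
 \mathbb E[\text{number of other factors}]&\le r^2\sum_{j\ge1}\frac1{e^{j/A}-1}\le r^2A(2+\ln A)\le3r^2\Lambda^2A,\\
 \mathbb E[\text{sum of $j$ over the factors from the $M_j$}]&\le r^2\sum_{j\ge1}\frac j{e^{j/A}-1}\le r^2\int_0^\infty\frac{x\,dx}{e^{x/A}-1}\le2r^2A^2 .
\end{align*}
In the second line, we bounded the terms by $A/j$ for $j\le A$ and by $2e^{-j/A}$ for $j>A$. By Markov's inequality, with probability at least $1/2$ none of the three quantities exceeds six times its bound. In that case the monomial is short.

Let $h'(W)$ count the short standard monomials of weight at most $W$. Summing over $W\in\mathbb Z$, we have $\sum h(W)z^W=\frac Z{1-z}$ and $\sum h'(W)z^W\ge\frac Z{2(1-z)}$. Also,
\[
 \sum_W\big(\rho_0(W)+s\rho_1(W)\big)z^W=\Big(z^{-\Lambda m_0}(1-z^d)+sz^{\Lambda^2A}\Big)\frac Z{1-z}.
\]
Here $z^{-\Lambda m_0}(1-z^d)\le e^{\Lambda^2/2}d/A\le de^{-\Lambda^2/6}\le de^{-\Lambda}$ and $z^{\Lambda^2A}=e^{-\Lambda}$. So the left side is at most $\eta\sum h'(W)z^W$. Hence some $W$ with $h'(W)>0$ has $\rho_0(W)+s\rho_1(W)\le\eta h'(W)$. Take the $\rho=h'(W)$ monomials it counts.

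Finally, there are at most $(15r^4A^2)^B$ short monomials. Since $\Lambda\ge600r^2$, the binary logarithm of this number is at most $3\Lambda^2B\le3\Lambda^5A\le A^2=C$.
\end{proof}

\subsection{Counting zeros}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Take $W$ and $w_1,\dots,w_\rho$ from Lemma~\ref{lem:choice}, and let
\[
 D(X)=\det\big(w_a(\sigma^jX)\big)_{0\le j<\rho,\;1\le a\le\rho}.
\]
By Claim~\ref{claim:basic}, $\deg w_a\le B_0n$, and $\Delta_{S_1}^Bw_a$ is a polynomial of degree at most $2Bn<Cn\le\ord\sigma$. Lemma~\ref{lem:wronskian}, applied to these polynomials, shows that $D\neq0$. Moreover, $\deg D\le\rho B_0n$.

Let $\Omega=\bigcup_{0\le j<\rho}\sigma^{-j}(S)$. The function $D$ has no poles in $\F\setminus\Omega$. Each maximal run of $S$ adds fewer than $\rho$ new points to $\Omega$, so $|\Omega|\le n+\rho2^{-C}n\le2n$. Define $\nu(\beta)$ to be $m_0$ on $S_0$, to be $-m_1$ on $S_1$, and to be $0$ elsewhere.

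Fix $\alpha\in\Omega$. Row $j$ of the matrix defining $D(\alpha\oplus T)$ is $\big(w_a(\beta\oplus T)\big)_a$, where $\beta=\sigma^j\alpha$. Consider the rows with $\beta\in S_0$. By Lemma~\ref{lem:zeros}, their coefficients of $T^m$ for $m<m_0$ form a matrix of rank at most $\rho_0(W)$. After invertible row operations over $\F$, all but at most $\rho_0(W)$ of these rows have order at least $m_0$, and the rest have order at least $0$.

Treat the rows from each of the at most $s$ classes $S_V$ in the same way, using Lemma~\ref{lem:poles}. In each class, all but at most $\rho_1(W)$ rows then have order at least $-m_1$, and the rest have order at least $-B$. Rows outside $S_0\cup S_1$ have order at least $0$. Each exceptional row falls short of $\nu$ by at most $B$, so
\[
 \ord_\alpha D\ge\sum_{j=0}^{\rho-1}\nu(\sigma^j\alpha)-\eta\rho B .
\]
For every $\beta\in S$ and every $0\le j<\rho$, exactly one $\alpha\in\Omega$ has $\sigma^j\alpha=\beta$. Summing over $\Omega$ gives
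\[
 \rho B_0n\ge\deg D\ge\rho\big(m_0|S_0|-m_1n\big)-2n\eta\rho B .
\]
By the choice of $\Lambda$, we conclude that
\[
 \frac{|S_0|}n\le\frac{B_0+m_1+2\eta B}{m_0}=\frac{290r^2}\Lambda+240r^2(d+s)e^{-\Lambda}\le\frac\delta2+240r^2e^{-600r^2/\delta}\le\delta.\qedhere
\]
\end{proof}

\section{Regular sets are designs}\label{sec:design}

A violation of the design inequality gives an unusually short vector in $\calE(S)$. We find a span of short vectors that is unchanged when a few points are deleted. Theorem~\ref{thm:generic} then shows that this span is in general position at almost every point, which is incompatible with its low degree.

\begin{proof}[Proof of Theorem~\ref{thm:design}]
Extending scalars preserves dimensions and regularity, so we may assume $\F$ is algebraically closed. Suppose $\calH$ and $(\calH_\alpha)_{\alpha\in S}$ violate Definition~\ref{def:design}, with $\dim\calH$ as small as possible. The lower bound needed on $\Lambda$ increases with $r$, so we may assume $\dim\calH=r$. By minimality, the inequality holds for every proper subspace $\calH'\subset\calH$ and the subspaces $\calH_\alpha\cap\calH'$. Subtracting, we get
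\begin{equation}\label{eq:quotient}
 \sum_{\alpha\in S}\big(\dim\calH_\alpha-\dim(\calH_\alpha\cap\calH')\big)>(k+\eps n)(r-\dim\calH').
\end{equation}

Let $f\in\F[X]^r$ be a column vector whose entries form a basis of $\calH$. This identifies $\calH$ with the row vectors in $\F^r$. Choose matrices $P_\alpha$ with row space $\calH_\alpha$, using the same matrix for equal subspaces, and let $V_\alpha=\ker P_\alpha$. Then $f\in\calE(S)$ and $\deg f<k$.

We claim that every polynomial $r\times t$ matrix $N$ of rank $t\ge1$ satisfies
\begin{equation}\label{eq:ranks}
 \sum_{\alpha\in S}\rk_{\F(X)}(P_\alpha N)>(k+\eps n)\,t .
\end{equation}
Choose $x_0\in\F$ such that $N(x_0)$ has rank $t$, and let $\calH'$ be its left kernel. The summand in \eqref{eq:quotient} is then $\rk(P_\alpha N(x_0))$, which is at most $\rk_{\F(X)}(P_\alpha N)$. This proves \eqref{eq:ranks}.

\medskip\noindent\emph{A gap in the degrees.}
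Put $\kappa=\eps n/(2r)$, and note that $\kappa\ge1$ since $n\ge2^C$. A reduced basis of $\calE(S)$ has a column of degree less than $k$, by Lemma~\ref{lem:popov}(i). Its other $r-1$ column degrees miss one of the $r$ intervals $(k+i\kappa,k+(i+1)\kappa]$ with $0\le i<r$. Call that interval $(\theta,\theta+\kappa]$, so that $k\le\theta\le k+\eps n/2$. Let $N$ consist of the $t\ge1$ columns of degree at most $\theta$, and let $t_\alpha=\rk_{\F(X)}(P_\alpha N)\le t$.

\medskip\noindent\emph{Deleting a few points.}
Partition $S$ into at most $5r/\eps$ parts of size at most $\kappa$. Fix a part $S_2$, and let $S_1=S\setminus S_2$. Let $G$ be a reduced basis of $\calE(S_1)$, and let $N'$ consist of its columns of degree at most $\theta$.

Since $\calE(S)\subseteq\calE(S_1)$, Lemma~\ref{lem:popov}(i) gives $N=N'Q$ for a polynomial matrix $Q$. Conversely, the columns of $\Delta_{S_2}N'$ lie in $\calE(S)$ and have degree at most $\theta+\kappa$. Because of the gap, they are combinations of the columns of $N$. Thus $N$ and $N'$ have the same column span over $\F(X)$. In particular, $Q$ is a $t\times t$ matrix and $\rk_{\F(X)}(P_\alpha N')=t_\alpha$.

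For each distinct matrix $P_\alpha$, choose a nonzero $t_\alpha\times t_\alpha$ minor of $P_\alpha N'$, taking $1$ if $t_\alpha=0$. Let $u$ be the product of these at most $s$ minors. It is nonzero, and it is a polynomial of degree at most $rs$ in the entries of $G$. By Theorem~\ref{thm:generic} with $d=rs$ and $\delta=\eps^2/(10r)$, it has at most $\delta n$ roots in $S_2$.

At every other $\alpha\in S_2$, the matrix $P_\alpha N'(\alpha)$ has rank $t_\alpha$. On the other hand, $P_\alpha N'(\alpha)Q(\alpha)=P_\alpha N(\alpha)=0$. Therefore
\begin{equation}\label{eq:drop}
 \rk N(\alpha)\le\rk Q(\alpha)\le t-t_\alpha .
\end{equation}

\medskip\noindent\emph{The final count.}
Taking all parts together, \eqref{eq:drop} holds at all but at most $(5r/\eps)\delta n=\eps n/2$ points of $S$. Choose a nonzero $t\times t$ minor of $N$. It has degree at most $t\theta$, and it vanishes to order at least $t_\alpha$ wherever \eqref{eq:drop} holds. Hence
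\[
 \sum_{\alpha\in S}t_\alpha\le t\theta+t\cdot\frac{\eps n}2\le(k+\eps n)\,t,
\]
which contradicts \eqref{eq:ranks}.
\end{proof}

\end{document}
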